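\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[The Corona Problem for Convex Domains]{The Corona Problem for Arbitrary Bounded Convex Domains}
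\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the corona problem for all bounded convex domains in \(\C^n\), with no assumption on the boundary: the corona theorem holds if and only if \(n=1\). More precisely, if \(\Omega\) is such a domain and \(n\ge2\), then \(H^\infty(Y)\) is a retract of \(H^\infty(\Omega)\) for every bounded simply connected domain \(Y\) of any dimension. The proof combines a Ramsey-type induction with a dichotomy for the affine limits of \(\Omega\). As a corollary, all these algebras have infinite-dimensional maximal ideal spaces and infinite stable rank, and they are mutually isomorphic as Banach spaces.
\end{abstract}

\maketitle

\section{Introduction}

For a bounded domain \(\Omega\subset\C^n\), let \(H^\infty(\Omega)\) be the Banach algebra of bounded holomorphic functions on \(\Omega\), and let \(M(H^\infty(\Omega))\) be its maximal ideal space. Point evaluations embed \(\Omega\) in this compact space, and one says that the \emph{corona theorem} holds on \(\Omega\) if the image is dense. This happens exactly when the condition
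\begin{equation}\label{e1}
\inf_{z\in\Omega}\ \max_{j}|f_j(z)|>0
\end{equation}
on finitely many \(f_j\in H^\infty(\Omega)\) guarantees a solution \(g_j\in H^\infty(\Omega)\) of the B\'ezout equation
\begin{equation}\label{e2}
\textstyle\sum_j f_jg_j=1 ;
\end{equation}
see \cite[Ch.~V]{Garnett}.

Carleson \cite{Carleson} proved the corona theorem for the unit disk \(\D\), and hence for every bounded convex planar domain. The algebra \(H^\infty(\D)\) is well behaved in other respects too. Its maximal ideal space has covering dimension two (Su\'arez \cite{Suarez}), and its Bass stable rank is one (Treil \cite{Treil}). Cole constructed a Riemann surface on which the corona theorem fails (see \cite{Gamelin}). Sibony \cite{Sibony} and Forn\ae ss--Sibony \cite{FS} constructed smooth pseudoconvex counterexamples, none of them convex.

In the positive direction, \eqref{e2} can be solved in Hardy spaces \(H^p\), \(p<\infty\), on the ball, on the polydisk and on strictly pseudoconvex domains \cite{Amar,Lin,AC}; see \cite{Xing} for recent work on \(C^2\) pseudoconvex domains. On the polydisk, Brudnyi \cite{Brudnyi} obtained bounded solutions for data in the slice algebra. Brudnyi and Withanachchi \cite{BW}, motivated by the corona problem for convex domains, proved a local-to-global principle for \eqref{e2} over \([M(H^\infty(\D))]^n\). They deduced that there is no corona over points with at most one coordinate in a trivial Gleason part.

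The present paper answers the question for every bounded convex domain. The boundary may have corners and flat pieces, it need not have any point of finite nonzero curvature, and the domain need not have any automorphisms.

\section{Main Results}

\begin{theorem}\label{te1}
The corona theorem holds on a bounded convex domain \(\Omega\subset\C^n\) if and only if \(n=1\). If \(n\ge2\), there are \(f_1,f_2\in H^\infty(\Omega)\) satisfying \eqref{e1} for which \eqref{e2} has no bounded holomorphic solution.
\end{theorem}

This covers the unit ball of every complex normed space of finite dimension at least two, and thus every bounded symmetric domain other than the disk. (The positive results in several variables announced in \cite{Patel} are incompatible with it.)

We say that \(H^\infty(Y)\) is a \emph{retract} of \(H^\infty(\Omega)\) if there are a holomorphic map \(F:\Omega\to Y\) and a unital algebra homomorphism \(\Pi:H^\infty(\Omega)\to H^\infty(Y)\) such that \(\Pi(h\circ F)=h\) for all \(h\in H^\infty(Y)\). Such a \(\Pi\) is automatically contractive. Theorem~\ref{te1} is a consequence of the following result.

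\begin{theorem}\label{te2}
Let \(\Omega\subset\C^n\), \(n\ge2\), be a bounded convex domain, and let \(Y\subset\C^M\) be a bounded simply connected domain. Then \(H^\infty(Y)\) is a retract of \(H^\infty(\Omega)\).
\end{theorem}

\begin{theorem}\label{te3}
Let \(\Omega\subset\C^n\), \(n\ge2\), be a bounded convex domain. Then:
\begin{itemize}
\item[(i)] Every sphere \(S^k\), \(k\ge2\), is a topological retract of \(M(H^\infty(\Omega))\). In particular, this space has infinite covering dimension.
\item[(ii)] The ring \(H^\infty(\Omega)\) has infinite Bass stable rank and is not Hermite.
\item[(iii)] The isomorphism class of the Banach space \(H^\infty(\Omega)\) depends neither on \(\Omega\) nor on \(n\).
\end{itemize}
\end{theorem}

Part (iii) contrasts with Bourgain's theorem \cite{Bourgain} that the polydisk algebras \(A(\D^n)\) are pairwise nonisomorphic. Retractions can be composed, so Theorem~\ref{te2} splits into two statements.

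\begin{theorem}\label{te4}
For every bounded simply connected domain \(Y\subset\C^M\), the algebra \(H^\infty(Y)\) is a retract of \(H^\infty(\D^2)\).
\end{theorem}

\begin{theorem}\label{te5}
For every bounded convex domain \(\Omega\subset\C^n\), \(n\ge2\), the algebra \(H^\infty(\D^2)\) is a retract of \(H^\infty(\Omega)\).
\end{theorem}

\begin{remark}
Both proofs follow one scheme. We mark finitely many points of \(\Omega\) with labels from \(Y\), and construct \(F\) so that it nearly takes the value of the label at each marked point. The marked points come in groups. We arrange that every bounded holomorphic function is, on some group, nearly a function of the label. The labels are treated one at a time. To treat a label \(x\), we join all points marked \(x\) by a connected curve on which \(F=x\). We then attach new configurations along this curve, for many generations. A bounded function must nearly attain its maximum on one of the curves, and so it is nearly constant there.

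The induction over labels follows the pattern of the partite construction of Ne\v set\v ril and R\"odl \cite{NR}. We also use dominating sets in the sense of \cite{BSZ} and Frankel's affine rescaling \cite{Frankel}. The dichotomy in Section~\ref{s5} is modeled on Zimmer's use of disks in the boundaries of rescaled limits \cite{Zimmer}. Lemma~\ref{connect} is a nonsmooth form of the Chow--Rashevskii connectivity argument.
\end{remark}

\section{Auxiliary Results}\label{s3}

Throughout, \(\Omega\) is a convex domain, and \(\cL(\Omega)\) is the set of complex affine functions \(\ell\) with \(\Re\ell>0\) on \(\Omega\). The linear part of \(\ell\) is denoted by \(\ell'\). A \emph{test function} is a holomorphic map \(g:\Omega\to\C^N\) with Euclidean norm \(|g|\le1\). By Montel's theorem, the test functions form a compact set under locally uniform convergence.

A polynomial \(\lambda\) is \emph{thin} if \(\lambda(0)=0\), \(\lambda(1)=1\), and \(\lambda(\overline\D)\) lies as close to \([0,1]\) as the context requires. Thin polynomials are obtained by approximating a Riemann map onto a narrow ellipse.

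Given a path \(\Phi_s\), \(0\le s\le1\), in an open subset of a Banach space, a Bernstein polynomial of high degree has the same end points and stays in that set for complex \(s\) near \([0,1]\). We may therefore substitute for \(s\) a function \(\lambda(u)\) with \(|u|\le1\), or a product of such functions. If \(\Omega\) is bounded, a holomorphic map that is continuous on \(\overline\Omega\), with values in \(Y\), is joined to any constant by a path of such maps: contract \(\Omega\) to a point and then move the constant. Substitution into this path will be called \emph{damping}.

\subsection{Approximate retractions}
Let \(Q\subset Y\) be compact, and let \(dm\) be normalized arc length on \(\T=\partial\D\). The \emph{defect} of a bounded Borel map \(G:Q\to\C^N\) is the supremum of
\[
\Bigl|\int G(y+\zeta v)\,dm(\zeta)-G(y)\Bigr|\quad\text{and}\quad\Bigl|\int \zeta\, G(y+\zeta v)\,dm(\zeta)\Bigr|
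\]
over all affine disks \(y+\overline\D v\subset Q\). A holomorphic map \(F:\Omega\to Y\), continuous on \(\overline\Omega\), is a \emph{\((Q,\eps,N)\)-retraction} if there is a finite family of Borel maps \(\sigma:Q\to\Omega\), with relatively compact ranges, such that
\begin{itemize}
\item \(\sup_Q|F\circ\sigma-\mathrm{id}|<\eps\) for each \(\sigma\);
\item for each test function \(g\), some \(g\circ\sigma\) has defect less than \(\eps\).
\end{itemize}

\begin{lemma}\label{limit}
Let \(\Omega\) be bounded, \(\ell\in\cL(\Omega)\) and \(x_0\in Y\). Suppose that for each \((Q,\eps,N)\) there is a sequence of \((Q,\eps,N)\)-retractions, with values in a fixed compact subset of \(Y\), such that for every \(\delta>0\) the maps tend to \(x_0\) uniformly on \(\{|\ell|\ge\delta\}\) and the ranges of their maps \(\sigma\) eventually lie in \(\{|\ell|<\delta\}\). Then \(H^\infty(Y)\) is a retract of \(H^\infty(\Omega)\).
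\end{lemma}

\begin{proof}
Exhaust \(Y\) by compact sets \(Q_j\), and consider the sequence given for \((Q_j,1/j,j)\). Damping with \(s=1-\lambda(\tau/(\tau+\ell))\) and very small \(\tau>0\), we may assume that its members equal \(x_0\) on \(\{\ell=0\}\). Their values still stay at distance greater than some \(\rho_j>0\) from \(\partial Y\). Take \(\rho_j\le1/j\) decreasing.

Choose inductively numbers \(\infty=\delta_1>\delta_2>\dots\to0\) and a member \(F_j\) of the \(j\)-th sequence such that
\[
|F_j-x_0|<2^{-j-1}\rho_j\ \text{ on }\{|\ell|\ge\delta_j\},\qquad
\sum_{i\le j}|F_i-x_0|<\tfrac12\rho_{j+1}\ \text{ on }\{|\ell|<\delta_{j+1}\},
\]
and such that the ranges of the maps \(\sigma\) of \(F_j\) lie in \(\{\delta_{j+1}\le|\ell|<\delta_j\}\). On that set, \(F:=x_0+\sum_i(F_i-x_0)\) differs from \(F_j\) by less than \(\rho_j\). Hence \(F\) maps \(\Omega\) holomorphically into \(Y\).

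Let \(S\) be a finite subset of the unit ball of \(H^\infty(\Omega)\), and let \(j\ge|S|^2\). Choose a map \(\sigma=\sigma_{S,j}\) of \(F_j\) such that \(g\circ\sigma\) has defect at most \(j^{-1/2}\) for all \(g\in S\). Fix an ultrafilter containing the tails of the directed set of pairs \((S,j)\), and put
\[
\Pi(g)(y)=\lim g(\sigma_{S,j}(y)).
\]
This is a unital homomorphism into the bounded functions on \(Y\), and \(\Pi(h\circ F)=h\).

It remains to see that \(\Pi(g)\) is holomorphic. A radial mollifier is an average of uniform measures on circles in complex lines. So, locally, \(g\circ\sigma_{S,j}\) differs from its convolution with a fixed mollifier by at most its defect. These convolutions are uniformly Lipschitz. The limit is therefore locally uniform and smooth, and it has defect zero, which gives \(\bar\partial\,\Pi(g)=0\).
\end{proof}

\subsection{Systems}
A \emph{disk} \(d\) in \(\Omega\) consists of a simply connected Lipschitz domain \(V\subset\C\), a point \(s_0\in V\), and a holomorphic embedding \(\gamma\) of a neighborhood of \(\overline V\) with \(\gamma(V)\subset\Omega\) and \(\gamma(\partial V)\subset\partial\Omega\). Its \emph{center} is \(c_d=\gamma(s_0)\). Let \(\mu_d\) be the image of harmonic measure at \(s_0\), and put \(\|F\|_d=\int|F|\,d\mu_d\).

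In each of Sections~\ref{s4} and~\ref{s5} we shall specify the disks that are allowed, a subclass of them called \emph{sheets}, and an algebra \(\cA(\Omega)\) of bounded holomorphic functions continuous on \(\overline\Omega\). We write \(\cA(\Omega,Y)\) for the maps with components in \(\cA(\Omega)\) and range relatively compact in \(Y\).

Fix \(Q,\eps,N\) and a number \(0<\beta<\eps/2\). Make the following choices.
\begin{itemize}
\item \emph{Labels} \(x_1,\dots,x_k\in Q\), and a Borel choice of a label \([y]\) with \(|[y]-y|<\beta/4\) for each \(y\in Q\).
\item Finitely many affine maps \(y_\iota:\overline\D\to Q\) such that every affine map \(\overline\D\to Q\) is uniformly within \(\beta/4\) of one of them.
\item A radius \(r_*<1\) such that the Poisson integral of \(|y_\iota-y_\iota(\zeta)|\) at \(r_*^2\zeta\) is less than \(\beta/8\), for all \(\iota\) and all \(\zeta\in\T\).
\item A finite set \(\Theta\subset\T\) such that each \(\zeta\in\T\) has a neighbor \(\zeta'\in\Theta\), with \(r_*\zeta'\) within pseudohyperbolic distance \(\eps\) of \(r_*\zeta\), and with \(|y_\iota(\zeta)-y_\iota(\zeta')|<\beta/8\) for all \(\iota\).
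\end{itemize}

A \emph{picture} is a family of holomorphic maps \(\psi_\iota:\D\to\Omega\) with relatively compact ranges. Its \emph{ports} are the points \(\psi_\iota(0)\), taken with each label within \(\beta/2\) of \(y_\iota(0)\), and the points \(\psi_\iota(r_*\zeta)\), \(\zeta\in\Theta\), taken with each label within \(5\beta/8\) of \(y_\iota(\zeta)\). Every label occurs. A picture is \emph{\(j\)-adapted} to \(g\) if \(|g(p)-g(p')|<\eps\) whenever its ports \(p,p'\) have the same label \(x_i\) with \(i\le j\).

A \emph{\(j\)-system} is a map \(F\in\cA(\Omega,Y)\) together with finitely many pictures, such that:
\begin{itemize}
\item[(a\(_j\))] every port \(p\) with label \(x_i\) satisfies \(|F(p)-x_i|<\beta\), and if \(i>j\), it is the center of a sheet \(d\) with \(\|F-x_i\|_d<\beta\);
\item[(b\(_j\))] for every test function, some picture is \(j\)-adapted to it.
\end{itemize}

Call \(F\) a \emph{model} for \(y_\iota\) if \(F\circ\gamma=y_\iota\) for a conformal parametrization \(\gamma\) of a sheet by \(\D\), and \(F\equiv y_\iota(0)\) on another sheet centered at \(\gamma(0)\). We assume that a recentered sheet is again a sheet. Then the ports of \(\psi_\iota(t)=\gamma(r_*t)\) satisfy (a\(_0\)). We shall obtain \(0\)-systems by combining models.

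\begin{lemma}\label{system}
A \(k\)-system is a \((Q,5\eps,N)\)-retraction.
\end{lemma}

\begin{proof}
For each picture, let \(\sigma(y)\) be a fixed port with label \([y]\). Then \(|F\circ\sigma-\mathrm{id}|<2\beta\). Suppose that the picture is \(k\)-adapted to \(g\). Let \(t\mapsto y+tv\) be within \(\beta/4\) of \(y_\iota\), and put \(G=g\circ\psi_\iota\). The label \([y]\) is carried by \(\psi_\iota(0)\), and the label \([y+\zeta v]\) by \(\psi_\iota(r_*\zeta')\). By the Schwarz lemma,
\[
|g(\sigma(y))-G(0)|<\eps,\qquad |g(\sigma(y+\zeta v))-G(r_*\zeta)|<3\eps .
\]
Since \(G\) is holomorphic, the defect of \(g\circ\sigma\) is at most \(4\eps\).
\end{proof}

\subsection{The induction step}
Fix \(j\ge1\) and write \(x=x_j\). A \emph{gadget} with \emph{root} \(o\in\Omega\) and constant \(C\) consists of a map \(U\), finitely many pictures, and a finite family \(\cE\) of disks, such that:
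\begin{itemize}
\item[(G1)] \(x+U\in\cA(\Omega,Y)\); the point \(x\) and the values of \(x+U\) are at distance at least \(1/C\) from \(\partial Y\); and \(x+U\) satisfies (a\(_j\)) with \(\beta-1/C\) in place of \(\beta\);
\item[(G2)] \(U\) vanishes on each disk of \(\cE\);
\item[(G3)] for each test function \(g\), either some picture is \(j\)-adapted to \(g\), or \(|g(c_e)|>|g(o)|+1/C\) for some \(e\in\cE\).
\end{itemize}

\begin{lemma}\label{wire}
Suppose that \(F\in\cA(\Omega,Y)\) and a finite family of pictures satisfy {\rm(a\(_j\))} and {\rm(b\(_{j-1}\))}. Let \(\cW\ni o\) be a finite union of disks, connected in \(\Omega\), on which \(F=x\). Suppose that every test function that is constant on \(\cW\) differs from this constant by less than \(\eps/2\) at all ports with label \(x\). Then \(F-x\) is a gadget with root \(o\), for some \(C\) and some family \(\cE\) of recentered disks of \(\cW\).
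\end{lemma}

\begin{proof}
If \(|g|\le|g(o)|\) on \(\cW\), the maximum principle makes \(g\) constant on \(\cW\), disk by disk. A picture that is \((j-1)\)-adapted to \(g\) is then \(j\)-adapted. So for each \(g\), either some picture is \(j\)-adapted, or \(|g(p)|>|g(o)|+c\) for some \(p\in\cW\) and \(c>0\). These conditions are open in \(g\), and Montel's theorem shows that finitely many pairs \((p,c)\) suffice.
\end{proof}

\begin{lemma}\label{hang}
Suppose that there is a constant \(C\) with the following property. For every disk \(d\), every compact subset \(A\) of its boundary and every \(\eta>0\), there are finite families \(\cG_\nu\), \(\nu\in\mathbb N\), of gadgets with constant \(C\) and roots on \(d\), and closed sets \(Z_U\subset\overline\Omega\) for \(U\in\cG_\nu\), such that:
\begin{itemize}
\item[(H1)] for each \(\nu\), the sets \(Z_U\) are disjoint and \(\sum_{U:\,z\notin Z_U}|U(z)|<\eta\) on \(\overline\Omega\); for large \(\nu\), they lie in any given neighborhood of \(A\);
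\item[(H2)] \(Z_U\) contains the ports of \(U\), and \(\mu_e(Z_U)>1-\eta\) for all sheets \(e\) of \(U\) and all disks \(e\) in its family \(\cE\);
\item[(H3)] \(\sum_{U\in\cG_\nu}U\to0\) uniformly on \(A\), and uniformly off each neighborhood of \(A\);
\item[(H4)] each point of \(A\) is the nontangential limit, within \(d\), of a sequence of roots \(o_\nu\) of gadgets in \(\cG_\nu\).
\end{itemize}
Then \(\Omega\) has a \(j\)-system.
\end{lemma}

\begin{proof}
Put \(K=4+\diam Y\) and let \(\eta<1/(KC)\). Suppose that \(F\in\cA(\Omega,Y)\) and \(\|F-x\|_d<\eta^2\). Choose a compact set \(A\) in the boundary of \(d\) with \(\mu_d(A)>1-\eta\) and \(|F-x|<\eta\) on \(A\). Consider
\[
F'=F+\sum_{U\in\cG_\nu}U
\]
for large \(\nu\). By (H1), \(|F'-x-U|<2\eta\) on \(Z_U\), and \(|F'-x|<2\eta\) at the other points near \(A\). Away from \(A\), the map \(F'\) is uniformly close to \(F\). So \(F'\in\cA(\Omega,Y)\). By (H2), \(F'\) satisfies (a\(_j\)) at the new ports, and \(\|F'-x\|_e<K\eta\) for every new disk \(e\in\cE\).

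By (H3), \(F'\to F\) boundedly and pointwise on \(\overline\Omega\) as \(\nu\to\infty\). Hence any finite list of strict inequalities for values or seminorms \(\|\cdot\|_e\) can be preserved, and so can the inequality \(|F-x|<\eta\) on \(A\).

We can thus repeat this addition along a sequence \(\nu_1<\nu_2<\cdots\). By (H4) and Fatou's theorem, every test function satisfies \(|g(c_d)|\le\sup|g(o)|+\eta\), the supremum being over all the roots used. By Montel's theorem, we may stop after finitely many additions and still have, for every \(g\), a root with \(|g(o)|>|g(c_d)|-2\eta\). By (G3), either a new picture is \(j\)-adapted to \(g\), or some new disk \(e\) satisfies
\begin{equation}\label{gain}
|g(c_e)|>|g(c_d)|+1/(2C).
\end{equation}
We call this operation \emph{processing} \(d\).

Take an integer \(q>2C\) and numbers \(\eta_1<\dots<\eta_q<1/(KC)\) with \(K\eta_i<\eta_{i+1}^2\). Start with \(F\equiv x\) and any disk, and process it with \(\eta_1\). Process the resulting disks one after another with \(\eta_2\), and continue for \(q\) generations, always preserving the inequalities already obtained. If no picture were \(j\)-adapted to \(g\), we could apply \eqref{gain} \(q\) times, contradicting \(|g|\le1\).
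\end{proof}

\section{Proof of Theorem~\ref{te4}}\label{s4}

In this section \(\Omega=\D^2\), and \(\cA(\Omega)\) is the bidisk algebra. The disks, all of which count as sheets, are the maps \(t\mapsto(a(t),b(t))\) with \(a,b\in\operatorname{Aut}\D\), centered at \(t=0\). Their images are graphs of automorphisms, and two distinct graphs have at most two common points in \(\overline\D^2\).

For \(p\in\T\) and \(\delta>0\), put \(u_{p,\delta}(z)=\delta/(1+\delta-\bar pz)\). On \(\overline\D\),
\begin{equation}\label{peak}
|u_{p,\delta}|\le\min\Bigl(1,\frac{\delta}{|z-p|}\Bigr)\le2\sqrt{\Re u_{p,\delta}},\qquad
|1-u_{p,\delta}|\le\min\Bigl(1,\frac{|z-p|}{\delta}\Bigr).
\end{equation}

Simple connectivity of \(Y\) is used only in the next lemma.

\begin{lemma}\label{damp}
Let \(F\in\cA(\D^2,Y)\), and let \(B\subset Y\) be an open ball with center \(x\). Let \(A\subset\T^2\) be a compact set with \(F(A)\subset B\) that meets each horizontal and each vertical circle in a finite set. Then there is a finite set \(E_0\subset\T\) with the following property.

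For every compact \(E\subset\T\setminus E_0\) there is a polynomial \(\Psi(z,w,s,t)\) in \(s,t\), with coefficients in \(\cA(\D^2)^M\), such that \(\Psi(z,w,0,0)=F(z,w)\) and, whenever \((z,s)\) and \((w,t)\) lie in
\[
\Sigma=(\overline\D\times\{0\})\cup(E\times[0,1]),
\]
we have \(\Psi\in Y\), and moreover \(\Psi\in B\) if \(s=1\), or \(t=1\), or \((z,w)\in A\).
\end{lemma}

\begin{proof}
Fix \(z_0\in\T\), and let \(f_s\) be a path of disk algebra maps into \(Y\) from \(F(z_0,\cdot)\) to the constant \(x\). For each of the finitely many \(q\) with \((z_0,q)\in A\), the path \(s\mapsto f_s(q)\) is homotopic in \(Y\), with fixed ends, to a path in \(B\). Let \(H_q(s,t)\) be the homotopy, and let \(P_q(s,t)\) be a Bernstein approximation in \(t\) of \(H_q(s,t)-H_q(s,0)\). For thin \(\lambda\) and small \(\delta\),
\[
\alpha_s(w)=f_s(w)+\sum_qP_q\bigl(s,\lambda(u_{q,\delta}(w))\bigr)
\]
is another path of maps into \(Y\) with the same ends, and \(\alpha_s(q)\in B\) for all \(s\) and \(q\).

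Let \(a(s,w)\) be a Bernstein approximation in \(s\) of \(\alpha_s(w)-\alpha_0(w)\). For all \(z\in\T\) near \(z_0\), the value \(F(z,w)+a(s,w)\) lies in \(Y\), and it lies in \(B\) if \(s=1\) or \((z,w)\in A\). Construct functions \(b(z,t)\) symmetrically. By compactness, \(\T\) is a union of finitely many closed arcs on each of which one \(a\) and one \(b\) work.

Let \((z,w)\) lie in a product of two such arcs. On the two sides \(st=0\) of the unit square, \(F(z,w)+a(s,w)+b(z,t)\) is a path in \(Y\) with ends in \(B\). Extend it to a map of the square into \(Y\) that sends the other two sides into \(B\). If \((z,w)\in A\), take the whole extension in \(B\). After Bernstein approximation, the extension has the form \(F+a+b+c(s,t)\), where \(c\) is a polynomial divisible by \(st\). The same \(c\) works at nearby points.

Subdividing, we obtain arcs \(I_i\) and functions \(a_i\), \(b_l\), \(c_{il}\) that work on \(I_i\), \(I_l\) and \(I_i\times I_l\), respectively. Let \(E_0\) be the set of end points of the arcs. By Runge's theorem, there are polynomials \(\vartheta_i\) arbitrarily close on \(E\) to the indicator of \(I_i\). Take
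\[
\Psi=F+\sum_i\vartheta_i(z)a_i(s,w)+\sum_l\vartheta_l(w)b_l(z,t)+\sum_{i,l}\vartheta_i(z)\vartheta_l(w)c_{il}(s,t).\qedhere
\]
\end{proof}

\begin{lemma}\label{bigadget}
Let \(\beta\) be small enough in terms of \(\eps\) and \(\dist(Q,\partial Y)\). If \(\D^2\) has a \((j-1)\)-system, then it has a gadget \(U\) for the label \(x=x_j\), with root \((0,0)\), which vanishes on the diagonal and satisfies
\begin{equation}\label{decay}
|U(z,w)|\le C\min(|1+z|,|1+w|)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let \(F\) be the given system. Put \(\eta=\sqrt\beta\) and \(B=B(x,\eta)\). Replace the sheets \((a(t),b(t))\) with label \(x\) by \((a(t),b(\omega t))\), with \(\omega\in\T\) near \(1\), so that their graphs differ from each other and from those of all other sheets. On the boundary of each of them, choose finitely many closed arcs of total measure greater than \(1-\eta\) on which \(F\in B\). Apply Lemma~\ref{damp} to the union of these arcs.

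Subdivide and slightly shrink the arcs so that they are pairwise disjoint, their coordinate projections are short arcs avoiding \(E_0\), and \(|a'|\) and \(|b'|\) vary by at most a factor \(2\) on each. Let \(A\) be their union, let \(E\) be the union of the two projections of \(A\), and take the corresponding \(\Psi\). Choose \(r_0>0\), less than a quarter of the distance between any two arcs, such that \(\Psi\in B\) whenever \((z,w)\) is within \(2r_0\) of \(A\) and \((z,s),(w,t)\) are close to \(\Sigma\). Distances in \(\overline\D^2\) are taken in the maximum metric.

\smallskip
\emph{The curve \(\cW\).} Let \(\rho>0\) be a parameter tending to \(0\). For a \emph{corner} \((p,q)\in\T^2\), consider the graph
\[
\Gamma(p,q)=\Bigl\{\frac{p-z}{p+z}\cdot\frac{q-w}{q+w}=\rho^2\Bigr\}.
\]
Two such graphs with the same \(q\) meet over \(z=0\), and two with the same \(p\) meet over \(w=0\).

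Let \(\theta\) be a small absolute multiple of \(\eps\). On each arc, let \(a_0,b_0\) be the values of \(|a'|,|b'|\) at one point. Take parameters \(\zeta_i\in\T\) along the arc with spacing \(\theta\rho/\sqrt{a_0b_0}\), and put \((p_i,q_i)=(a(\zeta_i),b(\zeta_i))\). List all these corners, arc after arc, and insert \((p_{i+1},q_i)\) between consecutive ones. Let \(\cW\) be the union of the corresponding graphs. It is connected. The first corner, and the corners inserted between different arcs, are called \emph{exceptional}; their number does not depend on \(\rho\).

By Hurwitz's theorem, \(\Gamma(p_i,q_i)\) meets its sheet at the parameter
\[
t_i=\zeta_i\Bigl(1-(2+o(1))\,\rho\big/\sqrt{|a'(\zeta_i)b'(\zeta_i)|}\Bigr).
\]
Consider the closed curve \(\zeta\mapsto\zeta\bigl(1-2\rho/\sqrt{|a'(\zeta)b'(\zeta)|}\bigr)\). Over the chosen arcs, each of its points is within pseudohyperbolic distance \(O(\theta)\) of some \(t_i\). Harmonic measure at \(0\) for the region inside this curve tends weakly to \(dm\). Hence a test function that is constant on \(\cW\) differs from that constant at the center of the sheet by at most \(O(\theta)+2\eta<\eps/2\).

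\smallskip
\emph{A function vanishing on \(\cW\).} For a corner \((p,q)\), put \(S=\sqrt{1-\bar pz}\,\sqrt{1-\bar qw}\), so that \(\Re S\ge0\), and put
\[
k_{p,q}=1-\frac{S^2-\rho^2(1+\bar pz)(1+\bar qw)}{(S+\rho)^2}.
\]
Then \(k_{p,q}=1\) on \(\Gamma(p,q)\), and \(|k_{p,q}|\le7\rho/\max(|S|,\rho)\). So \(h=\prod(1-k_{p,q}^4)\) vanishes on \(\cW\), and
\[
|h-1|\le\exp(7^4\mathsf S)-1,\qquad\text{where }\ \mathsf S=\sum_{(p,q)}\min\Bigl(1,\frac{\rho^2}{|z-p||w-q|}\Bigr)^2 .
\]
Let \(H\) be the sum of \(u_{p,\rho^2}+u_{q,\rho^2}\) over all corners, plus the sum of \(u_{p,\rho}+u_{q,\rho}\) over the exceptional corners. Then \(\Re H\ge0\), and \(H=O(\rho)\) uniformly off each neighborhood of \(E\). We claim that
\begin{equation}\label{sum}
\mathsf S\le \frac{C_0}{\theta}\,\mathbf 1_{\{\dist((z,w),A)\le2r_0\}}+C_1\Re\bigl(H(z)+H(w)\bigr),
\end{equation}
where \(C_0\) is absolute and \(C_1\) depends only on \(r_0\).

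We use the inequality \(\min(1,\xi\xi')^2\le\min(1,\xi)^2+\min(1,\xi')^2\). By \eqref{peak}, the second term in \eqref{sum} accounts for the exceptional corners and for the corners at distance at least \(r_0\) from \((z,w)\). The remaining corners belong to a single arc. For them take \(\xi=\rho\sqrt{a_0/b_0}/|z-p|\) and \(\xi'=\rho\sqrt{b_0/a_0}/|w-q|\). The spacings of the \(p_i\) and of the \(q_i\) are comparable to \(\theta\rho\sqrt{a_0/b_0}\) and \(\theta\rho\sqrt{b_0/a_0}\), so these corners contribute at most \(C_0/\theta\). This proves \eqref{sum}.

\smallskip
\emph{The new map.} Fix a thin \(\lambda\). Put \(u=H/(\sqrt\rho+H)\), and
\[
F_1=\Psi\bigl(z,w,\lambda(u(z)),\lambda(u(w))\bigr),\qquad
F_2=x+h\,e^{-7^4C_1(H(z)+H(w))}\,(F_1-x).
\]
For small \(\rho\), the points \((z,\lambda(u(z)))\) are close to \(\Sigma\), so \(F_1\) takes values in a fixed compact subset of \(Y\). Suppose that \((z,w)\) is within \(2r_0\) of \(A\), or that \(|H(z)|+|H(w)|\ge\rho^{1/4}\).In the latter case one of the last two arguments of \(\Psi\) is close to \(1\). In both cases \(F_1\in B\), and by \eqref{sum},
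\begin{equation}\label{amplify}
|F_2-x|\le\exp(7^4C_0/\theta)\,\eta<\dist(Q,\partial Y),
\end{equation}
provided that \(\beta\) is small. At all other points, \(F_2-F_1\to0\) uniformly. Hence \(F_2\in\cA(\D^2,Y)\), and \(F_2=x\) on \(\cW\).

Since \(\int|u|^2dm\le\Re u(0)\to0\), both \(u\) and \(H\) tend to \(0\) in measure on \(\T\), as well as pointwise in \(\D\). Estimate \eqref{sum} also holds with \(r_0\) arbitrarily small. It follows that \(F_2\to F\) pointwise in \(\D^2\), and in \(\|\cdot\|_d\) for each sheet \(d\) with a label other than \(x\). So \(F_2\) satisfies (a\(_j\)) for small \(\rho\).

Finally, the graph of an exceptional corner \((p,q)\) has a boundary point \((z_*,w_*)\) within \(2\rho\) of \((p,q)\). By \eqref{peak}, estimate \eqref{amplify} applies near the set \(\{z=z_*\}\cup\{w=w_*\}\). Multiply \(F_2-x\) by \((1-u_{z_*,\delta}(z))^2(1-u_{w_*,\delta}(w))^2\). For small \(\delta\), this preserves all the properties obtained. Apply an automorphism of \(\D^2\) that takes this graph to the diagonal and \((z_*,w_*)\) to \((-1,-1)\). Then \eqref{decay} holds, and Lemma~\ref{wire} completes the proof.
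\end{proof}

\begin{proof}[Proof of Theorem~\ref{te4}]
For \(\omega\in\T\) and \(0<r<1\), let \(T_{\omega,r}\) act in both coordinates by \(z\mapsto\omega(z+r)/(1+rz)\). Fix \(x_0\in Y\). Damping with
\[
s=(1-\lambda(u_{-1,\delta}(z)))(1-\lambda(u_{-1,\delta}(w))),\qquad\delta\to0,
\]
approximates any \(F\in\cA(\D^2,Y)\), pointwise in \(\D^2\) and in every \(\|\cdot\|_d\), by maps \(\widetilde F\) equal to \(x_0\) on \(\{z=-1\}\cup\{w=-1\}\). For such a map,
\begin{equation}\label{push}
\widetilde F\circ T_{\omega,r}^{-1}\to x_0\quad\text{uniformly off each neighborhood of }(\omega,\omega),\text{ as }r\to1 .
\end{equation}

The map \(F_\iota=y_\iota((z-w)/2)\) is a model for \(y_\iota\), with sheets \((t,-t)\) and \((t,t)\). For distinct points \(\omega_\iota\) and \(r\) near \(1\), the map \(x_0+\sum_\iota(\widetilde F_\iota-x_0)\circ T_{\omega_\iota,r}^{-1}\) is therefore a \(0\)-system.

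To pass from \(j-1\) to \(j\), we verify (H1)--(H4) with copies of the gadget \(U\) from Lemma~\ref{bigadget}. After an automorphism, \(d\) lies on the diagonal. Let
\[
Z=\{|1+z|\ge\kappa,\ |1+w|\ge\kappa\},
\]
with \(\kappa\) so small that (H2) holds for \((U,Z)\) and \(|U|<\eta/2\) off \(Z\). Fix a large \(D\), and put \(r=1-1/(D\nu)\). Let \(\cG_\nu\) consist of the gadgets \(U\circ T_{\omega,r}^{-1}\), with sets \(T_{\omega,r}(Z)\), where \(\omega^\nu=1\) and \((\omega,\omega)\) is within \(2\pi/\nu\) of \(A\). By \eqref{decay},
\[
|U\circ T_{\omega,r}^{-1}(z,w)|\le C'\bigl(D\nu\max(|z-\omega|,|w-\omega|)\bigr)^{-2},
\]
and \(T_{\omega,r}(Z)\) lies within \(C'/(\kappa D\nu)\) of \((\omega,\omega)\). At any point, all the terms but one add up to \(O(D^{-2})\). This gives (H1) for large \(D\). The same estimate and the vanishing of \(U\) on the diagonal give (H3). The roots \((r\omega,r\omega)\) satisfy (H4).

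By Lemmas~\ref{hang} and~\ref{system}, \((Q,\eps,N)\)-retractions in \(\cA(\D^2,Y)\) exist for all \((Q,\eps,N)\). By \eqref{push} with \(\omega=1\), Lemma~\ref{limit} applies with \(\ell=1-z\).
\end{proof}

\section{Proof of Theorem~\ref{te5}}\label{s5}

From now on \(Y=\D^2\). We denote the given bounded convex domain by \(\Omega_0\), and use \(\Omega\) for its affine limits.

\subsection{Affine limits}
A convex domain is \emph{proper} if it contains no complex line. For such a domain \(\Omega\) and \(a\in\Omega\), the Hahn--Banach theorem gives the equality in the following definition of a norm:
\begin{equation}\label{norm}
\|v\|_a:=\frac1{\sup\{r:a+r\D v\subset\Omega\}}=\sup_{\ell\in\cL(\Omega)}\frac{|\ell'(v)|}{\Re\ell(a)} .
\end{equation}
By John's theorem, an affine map takes \(a\) to \(0\) and makes \(|v|/\sqrt n\le\|v\|_0\le|v|\). We call this \emph{normalizing at \(a\)}.

For convex domains containing \(0\), convergence \(\Omega_\nu\to\Omega\) means convergence of the Minkowski functionals. The normalized domains form a compact set. If \(\Omega_\nu\to\Omega\), the polar bodies converge, so each \(\ell\in\cL(\Omega)\) is a limit of functions \(\ell_\nu\in\cL(\Omega_\nu)\).

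Let \(\cA(\Omega)\) be the algebra generated by the constants and the functions \(1/(1+\ell)\), \(\ell\in\cL(\Omega)\). To \emph{perturb} an element of \(\cA(\Omega)\) to \(\Omega_\nu\) is to replace each \(\ell\) in a formula for it by \(\ell_\nu\).

We allow two kinds of disks: sections of \(\Omega\) by complex lines, which are the sheets, and bounded disks \(\gamma\) that are \emph{transversal}, meaning that the tangent complex line at each boundary point meets \(\Omega\). Sheets are transversal in this sense too. When \(\Omega_\nu\to\Omega\), the sections by converging lines converge, and so their harmonic measures converge weakly.

Fix an integer \(m\ge2\), to be specified below. Choose \(\ell_1,\dots,\ell_n\in\cL(\Omega)\) with independent linear parts, and put
\[
v_R=\prod_i\lambda\bigl(R/(R+\ell_i)\bigr)^m .
\]
This function has values near \([0,1]\), is \(O((1+|z|)^{-m})\), and tends to \(1\) locally uniformly on \(\overline\Omega\) as \(R\to\infty\).

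Let \(F\in\cA(\Omega,Y)\) and \(x\in Y\). Since \(Y\) is convex, \(x+v_R(F-x)\) belongs to \(\cA(\Omega,Y)\). Taking \(R\) large and perturbing, we obtain maps \(F_\nu\in\cA(\Omega_\nu,Y)\), with values in a fixed compact set, such that
\begin{equation}\label{transplant}
|F_\nu(z)-x|\le C(1+|z|)^{-m}.
\end{equation}
We call this \emph{transplanting}. If \(F\) is a \(j\)-system or a \((Q,\eps,N)\)-retraction, then so is \(F_\nu\) for large \(\nu\), with the same pictures, lines or maps \(\sigma\). Indeed, all the inequalities involved are strict, and test functions on \(\Omega_\nu\) subconverge to test functions on \(\Omega\).

Call \(\Omega\) \emph{rigid} if \(\Omega+\tau\e\subset\Omega\) for a fixed vector \(\e\ne0\) and all \(\tau\in\C\) with \(\Re\tau\ge0\). The \emph{depth} of \(z\in\Omega\) is then
\[
\delta(z)=\sup\{s>0:z-s\e\in\Omega\}=1/\|\e\|_z .
\]
Let \(\cC\) be the class of proper rigid domains that are, up to translation, limits of affine images of \(\Omega_0\). It is invariant under affine maps, and its normalized members form a compact set; here \(\e\) is scaled so that \(\delta(0)=1\). The class is nonempty: normalize \(\Omega_0\) at points approaching a smooth boundary point along the normal, and pass to a limit.

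\begin{lemma}\label{reduce}
If some \(\Omega\in\cC\) has a \((Q,\eps,N)\)-retraction in \(\cA(\Omega,Y)\) for every \((Q,\eps,N)\), then Theorem~\ref{te5} holds for \(\Omega_0\).
\end{lemma}

\begin{proof}
Let \(T_\nu\Omega_0\to\Omega\) with \(T_\nu\) affine, and put \(a_\nu=T_\nu^{-1}(0)\). Since \(\Omega\) is unbounded, we may assume that \(a_\nu\to\zeta\in\partial\Omega_0\). Take \(\ell\in\cL(\Omega_0)\) with \(\ell(\zeta)=0\). By \eqref{norm},
\[
|\ell(z)-\ell(a_\nu)|\le C\,|T_\nu z|\,\Re\ell(a_\nu),
\]
and \(\ell(a_\nu)\to0\). By \eqref{transplant}, the transplanted maps \(F_\nu\circ T_\nu\) satisfy the hypotheses of Lemma~\ref{limit}.
\end{proof}

\subsection{The dichotomy}
Consider the following condition on \(\cC\):
\begin{equation}\tag{R}\label{R}
\exists\,L>0:\qquad\|v\|_{a+L\delta(a)\e}\le\tfrac12\|v\|_a\quad\text{for all }\Omega\in\cC,\ a\in\Omega,\ v\in\C^n .
\end{equation}

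\begin{lemma}\label{flat}
If \eqref{R} fails, the hypothesis of Lemma~\ref{reduce} holds.
\end{lemma}

\begin{proof}
Take counterexamples with \(L\to\infty\), normalize at \(a+L\delta(a)\e\), and pass to a limit. We obtain \(\Omega\in\cC\) with \(0\in\Omega\) and \(\zeta:=-\e\in\partial\Omega\), and a vector \(v\ne0\) with \(\zeta+\D v\subset\overline\Omega\). Take \(\ell_1\in\cL(\Omega)\) with \(\ell_1(\zeta)=0\) and \(\ell_1'(\e)=1\). Necessarily \(\ell_1'(v)=0\).

The convex set \(V=\{s:\zeta+sv\in\overline\Omega\}\) has interior and is not \(\C\). By convexity, \(\zeta+sv+t\e\in\Omega\) whenever \(s\in\operatorname{int}V\) and \(\Re t>0\). After an affine change of \(s\), which moves \(\zeta\) along this line, \(0\) is a smooth boundary point of \(V\) with inner normal \(1\).

For large \(q\), separate \(\zeta-v/q^2\) strictly from \(\overline\Omega\). After normalization this gives \(\ell_2\in\cL(\Omega)\) with \(\ell_2(\zeta+sv/q)=cs+b\), where \(|c|=1\) and \(0\le b\le1/q\). Since \(qV\) tends to the right half-plane, \(c\to1\) as \(q\to\infty\).

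Let \(\sigma_0(t,s)=\zeta+\tau t\e+sv/q\). On any given compact subset of \(\{\Re t>0,\Re s>0\}\), the map \(\sigma_0\) has values in \(\Omega\), and \((\ell_1/\tau,\ell_2)\circ\sigma_0\) is arbitrarily close to the identity, when \(q\) is large and then \(\tau\) is small. Apply the Cayley transform in both coordinates, and multiply the resulting map \(\Omega\to\D^2\) by a constant slightly less than \(1\). This is a \((Q,\eps,N)\)-retraction with a single, holomorphic, map \(\sigma\).
\end{proof}

For the rest of the section we assume \eqref{R}. Iterating it, and using \eqref{norm} for the lower bound, we find \(\alpha>0\) and \(C\) such that
\begin{equation}\label{scale}
\Lambda^{-1}\|v\|_a\le\|v\|_{a+(\Lambda-1)\delta(a)\e}\le C\Lambda^{-\alpha}\|v\|_a,\qquad\Lambda\ge1 .
\end{equation}
This has two consequences. First, the projection of \(\Omega\) along \(\e\) is onto. So, in coordinates with \(\e=(1,0)\),
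\[
\Omega=\{(t,w)\in\C\times\C^{n-1}:\Re t>\varphi(w)\},\qquad\delta=\Re t-\varphi(w),
\]
where \(\varphi\) is a finite convex function that is not affine on any complex line. Second,
\begin{equation}\label{shrink}
\inf_{|v|=1}\|v\|_a\to\infty\quad\text{as }\delta(a)\to0\text{ with }a\text{ bounded}.
\end{equation}
We now fix \(m\ge2n/\alpha+2\). A set of points is \emph{\(\theta\)-separated} if \(\|a-a'\|_a\ge\theta\) for all its distinct points \(a,a'\).

\begin{lemma}\label{count}
Let \(X\subset\Omega\in\cC\) be a \(\theta\)-separated set of points of equal depth, with \(\theta\le1\). For all \(z\) and all \(R\ge1\),
\[
\#\{a\in X:\|z-a\|_a\le R\}\le C_\theta R^{2n/\alpha},\qquad
\sum_{a\in X,\ \|z-a\|_a>R}\|z-a\|_a^{1-m}\le C_\theta/R,
\]
where \(C_\theta\) depends only on \(\theta\) and \(\cC\).
\end{lemma}

\begin{proof}
Let \(r\) be the common depth. Put \(\Lambda=(10CR)^{1/\alpha}\), with \(C\ge1\) from \eqref{scale}, and \(h=(\Lambda-1)r\). If \(\|z-a\|_a\le R\), then \(\|z-a\|_{a+h\e}\le1/10\). Thus \(b=z+h\e\in\Omega\), and by \eqref{norm} the norms at \(b\) and at \(a+h\e\) agree within a factor \(2\). In the norm \(\|\cdot\|_b\), all such points \(a\) lie in the unit ball about \(z\), and by \eqref{scale} they are at least \(\theta/(2\Lambda)\) apart. Comparing volumes gives the first estimate. The second follows by dyadic summation.
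\end{proof}

\subsection{Curves}
In the next lemma a parabola is used in place of a line, because all linear sections of \(\Omega\) may be unbounded.

\begin{lemma}\label{curve}
There is a constant \(C\) such that, for all \(a\in\Omega\in\cC\), there are a bounded transversal disk \(d_a\) centered at \(a\) and a function \(\chi_a\in\cA(\Omega)\) with
\[
\chi_a=1\ \text{ on }d_a,\qquad|\chi_a(z)|\le C(1+\|z-a\|_a)^{-m}.
\]
If \(\Omega_\nu\to\Omega\), there are perturbations of \(\chi_a\) that equal \(1\) on bounded transversal disks converging to \(d_a\).
\end{lemma}

\begin{proof}
Normalize at \(a=0\). The section of \(\Omega\) by a complex \(2\)-plane \(\{t\e+s\e'\}\) has the form \(\{\Re t>\psi(s)\}\), where \(\psi\) is convex, not affine, and \(\psi(0)<0\). Subtract from \(\psi\) the mean of two distinct subgradients and rescale \(s\); this amounts to changing \(\e'\). We may thus assume that \(\psi(s)\ge|\Re s|-K\) for some \(K>0\).

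Choose \(\tau>0\) with \(\tau(K+1)^2<\min(1,-\psi(0))\). The parabola \(t=\tau s^2\) lies outside \(\overline\Omega\) when \(|\Re s|=K+1\). The set \(V\) of those \(s\) with \(|\Re s|<K+1\) and \((\tau s^2,s)\in\Omega\) is bounded. For \(s\in\partial V\), the tangent line contains the point
\[
(\tau s^2,s)-(2\tau s^2,s)=(-\tau s^2,0)\in\Omega .
\]
By convexity, the parabola crosses \(\partial\Omega\) outward, at a positive rate, as \(|s|\) increases. So \(V\) is a star-shaped Lipschitz domain and defines a transversal disk. These properties persist under small changes of the curve and of the domain.

Extend \(t\) and \(s\) to linear functions on \(\C^n\). Put
\[
u=\prod_i\bigl(R/(R+\ell_i)\bigr)^{m+2},\qquad\chi_a=(1+t-\tau s^2)\,u/u(0).
\]
For large \(R\), the level set \(\{\chi_a=1\}\) in our plane contains a curve through \(0\) that is close to the parabola over a neighborhood of \(\overline V\). Let \(d_a\) be the disk it defines. The same construction, with perturbed \(\ell_i\) and a uniform constant, works in all nearby domains. Compactness of the set of normalized members of \(\cC\) gives a single constant \(C\).
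\end{proof}

\begin{lemma}\label{connect}
Let \(d,d'\) be disks in \(\Omega\in\cC\). There are points \(p_0\in d,\ p_1,\dots,p_q\in d'\) of \(\Omega\), functions \(\ell_i\in\cL(\Omega)\) with \(\Re\ell_i\ge\delta\), and numbers \(r_i>0\) with arbitrarily small sum, such that
\[
\ell_i(p_{i-1})=\ell_i(p_i)=r_i,\qquad1\le i\le q .
\]
(Only the end points \(p_0\) and \(p_q\) are required to lie on the disks.)
\end{lemma}

\begin{proof}
Let \(K\) be a large integer. Let \(\widetilde\varphi\le\varphi\) be a convex \(C^{1,1}\) function, for instance a Moreau envelope, with \(\varphi-\widetilde\varphi<K^{-2}\) on a fixed large ball. Over this ball, the hypersurface
\[
S=\{\Re t=\widetilde\varphi(w)+K^{-2}\}
\]
lies in \(\Omega\). Each of \(d,d'\) runs from the interior to \(\partial\Omega\), so it meets \(S\), at points \(p,p'\) that stay bounded as \(K\to\infty\).

Lift polygonal paths in the \(w\)-space to \(S\) by the rule \(dt=2\partial\widetilde\varphi\). By Stokes' theorem, going around a square in a complex line changes \(t\) by \(\pm i\iint\Delta\widetilde\varphi\). This integral depends continuously on the square. For one fixed square it is bounded below independently of \(K\), because \(\varphi\) is not affine on that line. By the intermediate value theorem, \(p\) and \(p'\) are joined by the lift of a polygon whose size and number of sides are bounded independently of \(K\).

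Divide each side into \(K\) equal steps \([w_{i-1},w_i]\), and let \(p_i\) be the lifts of the division points. For each \(w\), let \(L_w\) be a complex affine function whose real part is the tangent plane of \(\widetilde\varphi\) at \(w\), so that \(\Re L_w\le\varphi\). Let \(L_i\) be the average of \(L_w\) over the \(i\)-th step.

The lifting rule says that \(t-L_i\) has the same value at \(p_{i-1}\) and \(p_i\). Define \(\ell_i\) by subtracting the imaginary part of this value. By convexity, the remaining real part \(r_i\) is at most \(K^{-2}\) plus the length of the step times the increment of the directional derivative of \(\widetilde\varphi\) along it. These increments telescope along each side, so \(\sum r_i=O(1/K)\).
\end{proof}

\subsection{Construction of systems}
We first describe how to \emph{localize} a system at a given point \(\zeta\in\partial\Omega\). Normalize \(\Omega\) at \(\zeta+\e/\nu\), and pass to a subsequence converging to some \(\Omega'\in\cC\). Transplant a system from \(\Omega'\) and pull it back to \(\Omega\). By \eqref{transplant} and \eqref{shrink}, we obtain systems \(F_\nu\) in \(\Omega\), with values in a fixed compact subset of \(Y\), such that
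\begin{equation}\label{local}
|F_\nu(z)-x|\le C(1+M_\nu|z-\zeta|)^{-m},\qquad M_\nu\to\infty .
\end{equation}
Their ports, and the harmonic measures of their sheets, concentrate at \(\zeta\). Models can be localized in the same way, with (a\(_0\)) preserved at their ports.

Every \(\Omega\in\cC\) has a model for \(y_\iota\). Indeed, take \(\zeta\in\partial\Omega\) and \(\ell\in\cL(\Omega)\) with \(\ell(\zeta)=0\) and \(\ell'(\e)=1\), and put \(F=y_\iota((\ell-1)/(\ell+1))\). As the two sheets, use the line \(\zeta+\C\e\) and a line through \(\zeta+\e\) inside \(\{\ell=1\}\). Localizing these models at distinct boundary points and adding their deviations from a common constant gives a \(0\)-system in every \(\Omega\in\cC\).

\begin{lemma}\label{gadget}
Let \(\beta\) be small enough in terms of \(\eps\), \(\dist(Q,\partial Y)\) and \(\cC\). Suppose that every member of \(\cC\) has a \((j-1)\)-system. Then there is a constant \(C\) with the following property. For each \(o\in\Omega\in\cC\) and each complex line \(\Gamma\ni o\), there is a gadget \(U\) for \(x=x_j\), with root \(o\) and constant \(C\), such that
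\begin{equation}\label{gadgetbound}
|U(z)|\le C\,(1+\|z-o\|_o)^{-m}\inf_{z'\in\Gamma}\|z-z'\|_o ,
\end{equation}
and \(\|p-o\|_o\le C\) for all its ports and all centers \(p\) of its disks.
\end{lemma}

\begin{proof}
Normalize at \(o=0\). By compactness, it suffices to construct gadgets with a common constant along the tail of any convergent sequence \((\Omega_\nu,\Gamma_\nu)\to(\Omega,\Gamma)\). We work first in \(\Omega\).

Choose a linear function \(f\) vanishing on \(\Gamma\), and a point \(\zeta\in\partial\Omega\) with \(f(\zeta)=1\). Localize a \((j-1)\)-system at \(\zeta\), and multiply its deviation from \(x\) by \(f\). By \eqref{local}, this changes it by an arbitrarily small amount, uniformly on \(\Omega\). We obtain a \((j-1)\)-system
\[
F=x+fU_1,
\]
where \(U_1\) contains a factor \(v_R\). Tilt the sheets with label \(x\) slightly, so that their lines differ from those of the other sheets.

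\smallskip
\emph{Curves near the sheets.} Put \(\eta=\sqrt\beta\). Choose a compact set \(A\) in the union of the boundaries of the sheets with label \(x\), of measure greater than \(1-\eta\) for each of them, on which \(|F-x|<\eta\). This inequality persists on the \(2r_0\)-neighborhood of \(A\), for some \(r_0>0\).

For small \(r\), consider the points of these sheets that have depth \(r\) and are within \(r_0\) of \(A\). Let \(X\) be a maximal \(\theta\)-separated set of such points, with \(\theta=\eps/10\). Put
\[
h=\prod_{a\in X}(1-\chi_a).
\]
By Lemmas~\ref{count} and~\ref{curve}, \(|h|\le C(\eps)\), a constant depending only on \(\eps\) and \(\cC\). By \eqref{shrink}, as \(r\to0\) we have \(h\to1\) uniformly off the \(2r_0\)-neighborhood of \(A\), and pointwise off the boundaries of these sheets. Assume that \(C(\eps)\eta<\dist(Q,\partial Y)\). Then for small \(r\), the map \(x+h(F-x)\) belongs to \(\cA(\Omega,Y)\) and satisfies (a\(_j\)).

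Suppose that a test function \(g\) equals a constant \(c\) on \(X\). By maximality and the Schwarz lemma, \(|g-c|\le2\theta\) at all the points of depth \(r\) considered above. On each sheet, harmonic measure for the part \(\{\delta>r\}\) tends weakly to that of the whole sheet. So for small \(r\), at every port with label \(x\),
\[
|g-c|\le2\theta+2\eta<\eps/2 .
\]

\smallskip
\emph{Connecting the curves.} Use Lemma~\ref{connect} to join each disk \(d_a\), \(a\in X\), to \(\Gamma\cap\Omega\). Let \(B\) be the product of the functions \((\ell_i-r_i)/(\ell_i+r_i)\) over all the steps of all these chains. Then \(|B|\le1\), and \(B\to1\) pointwise in \(\Omega\) as \(\sum r_i\to0\). Since
\[
\int|1-B|^2d\mu_d\le2\bigl(1-\Re B(c_d)\bigr),
\]
we also have \(B\to1\) in every \(\|\cdot\|_d\). Put
\[
U=\lambda(B)\,h\,f\,U_1 .
\]
Because \(Y\) is convex, \(x+U\in\cA(\Omega,Y)\) for thin \(\lambda\). It satisfies (a\(_j\)) when \(\sum r_i\) is small. It equals \(x\) on the connected set \(\cW\) formed by \(\Gamma\cap\Omega\), the disks \(d_a\), and the linear sections through consecutive points of the chains. By Lemma~\ref{wire}, \(U\) is a gadget.

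\smallskip
\emph{Perturbation.} Perturb \(B\), \(h\) and \(U_1\) to \(\Omega_\nu\), and replace \(f\) by linear functions \(f_\nu\to f\) vanishing on \(\Gamma_\nu\). The resulting maps \(U_\nu\) converge to \(U\) on bounded sets and satisfy \eqref{gadgetbound} with a common constant. Hence (G1) holds for large \(\nu\), with a common constant.

Each disk of \(\cE\) is a limit of disks on which \(U_\nu\) vanishes: we use \(\Gamma_\nu\), lines in the perturbed hyperplanes \(\{\ell_{i,\nu}=r_i\}\), and the perturbed disks of Lemma~\ref{curve}. This gives (G2). By Montel's theorem, (G3) passes from \(\Omega\) to \(\Omega_\nu\) for large \(\nu\), with twice the constant.
\end{proof}

\begin{lemma}\label{verify}
Under the hypotheses of Lemma~\ref{gadget}, every \(\Omega\in\cC\) has a \(j\)-system.
\end{lemma}

\begin{proof}
We verify the hypothesis of Lemma~\ref{hang}. Fix a disk \(d\), parametrized by \(\gamma\), together with \(A\) and \(\eta\). We shall choose a large \(R\), then a large \(\Lambda\), and then let \(r=1/\nu\to0\). Put \(h=(\Lambda-1)r\).

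Let \(X_r\) be the set of points of \(d\) that have depth \(r\) and are within \(\sqrt r\) of \(A\). Choose a maximal set \(X\subset X_r\) such that \(X+h\e\) is \(\frac12\)-separated. For \(a\in X\), let \(U_a\) be the gadget of Lemma~\ref{gadget} with root \(a\), taking for \(\Gamma\) the tangent line to \(d\) at \(a\). Put
\[
Z_a=\{z\in\overline\Omega:\|z-a\|_a\le R\}.
\]
By \eqref{gadgetbound}, \(|U_a(z)|\le C(1+\|z-a\|_a)^{1-m}\).

\smallskip
\emph{Proof of {\rm(H2)}.} A bounded number of functions \(\ell\in\cL(\Omega)\) with \(\ell(a)=1\) compute the norm \eqref{norm} at \(a\) up to a factor \(2\). The function \(\Re(\ell/(R'+\ell))\) is nonnegative, is at least \(1/2\) where \(|\ell|\ge R'\), and is \(O(1/R')\) at the center of each disk \(e\) of \(U_a\). Integrating it against \(\mu_e\) gives \(\mu_e(Z_a)\ge1-O(1/R)\). So (H2) holds for large \(R\).

\smallskip
\emph{Proof of {\rm(H1)}.} Given \(z\), at most one \(a\in X\) satisfies \(\|z-a\|_{a+h\e}\le1/10\), by separation. For large \(\Lambda\), \eqref{scale} shows that every \(z\in Z_a\) satisfies this inequality. So the sets \(Z_a\) are disjoint. If this one index exists and \(z\notin Z_a\), then \(|U_a(z)|\le CR^{1-m}\).

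For the other indices, use \eqref{scale} and apply Lemma~\ref{count} to the set \(X+h\e\) and the point \(z+h\e\). This bounds their total contribution by \(O(\Lambda^{-\alpha})\). Finally, the sets \(Z_a\) shrink toward \(A\) by \eqref{shrink}.

\smallskip
\emph{A transversality estimate.} Let \(z=\gamma(s)\in X_r\), and let \(z'=\gamma(s')\) lie in the closure of \(d\). For fixed \(R'\) and small \(r\), we claim that
\begin{equation}\label{trans}
\|z'-z\|_{z+h\e}\le R'\quad\Longrightarrow\quad|s'-s|\le C'r,
\end{equation}
with \(C'\) independent of \(r\).

By \eqref{shrink}, \(s'-s\to0\) as \(r\to0\). Take \(\ell\in\cL(\Omega)\) with \(\ell'(\e)=1\), \(\Re\ell\ge\delta\) and \(\ell(z)=r\). Its linear part is bounded, since \(\varphi\) is locally Lipschitz. By transversality, the tangent line at \(z\) contains a point at bounded distance whose depth is bounded below. Therefore \(|(\ell\circ\gamma)'(s)|\ge c>0\). By \eqref{norm},
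\[
\tfrac12c\,|s'-s|\le|\ell(z')-\ell(z)|\le R'\Lambda r,
\]
which proves \eqref{trans}.

\smallskip
\emph{Proof of {\rm(H3)}.} The set \(X\) is itself \(\frac12\)-separated. Convergence off each neighborhood of \(A\) follows from \eqref{shrink} and Lemma~\ref{count}.

Now let \(z'\in A\). The terms with \(\|z'-a\|_a>R'\) contribute \(O(1/R')\), and the number of remaining terms is bounded in terms of \(R'\). For each of those, \eqref{trans} shows that \(z'\) is at Euclidean distance \(O(r^2)\) from the tangent line at \(a\). Since \(\|v\|_a=O(|v|/r)\), estimate \eqref{gadgetbound} gives \(|U_a(z')|=O(r)\). Let \(r\to0\) and then \(R'\to\infty\).

\smallskip
\emph{Proof of {\rm(H4)}.} Let \(\gamma(s_*)\in A\). By transversality and concavity of \(\delta\), there is a point \(\gamma(s)\in X_r\) with \(|s-s_*|=O(r)\). By maximality of \(X\) and \eqref{trans}, some \(a=\gamma(s_a)\in X\) satisfies \(|s_a-s_*|=O(r)\). Since \(\delta\circ\gamma\) is locally Lipschitz and \(\delta(a)=r\), the parameter \(s_a\) is at distance at least \(cr\) from the boundary of the parameter domain. So the approach is nontangential.
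\end{proof}

\begin{proof}[Proof of Theorem~\ref{te5}]
If \eqref{R} fails, apply Lemmas~\ref{flat} and~\ref{reduce}. If it holds, fix \((Q,\eps,N)\) and a sufficiently small \(\beta\). Every member of \(\cC\) has a \(0\)-system, and hence a \(k\)-system by Lemma~\ref{verify} and induction. Lemmas~\ref{system} and~\ref{reduce} complete the proof.
\end{proof}

\section{Proofs of Theorems~\ref{te1}--\ref{te3}}

\begin{proof}[Proof of Theorem~\ref{te2}]
Compose the retractions given by Theorems~\ref{te5} and~\ref{te4}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te1}]
For \(n=1\), use the Riemann mapping theorem and Carleson's theorem. For \(n\ge2\), apply Theorem~\ref{te2} to the simply connected shell \(Y=\{y\in\C^2:1<|y|<2\}\). The components \(f_1,f_2\) of \(F\) satisfy \eqref{e1}. If \(f_1g_1+f_2g_2=1\) with \(g_1,g_2\in H^\infty(\Omega)\), then
\[
y_1\Pi(g_1)+y_2\Pi(g_2)=1\quad\text{on }Y .
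\]
By Hartogs' theorem this identity extends to \(y=0\), which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te3}]
(i) Let \(Y\) be a tubular neighborhood in \(\C^{k+1}\) of the real unit sphere \(S^k\), so narrow that \(|\sum y_i^2-1|<1/2\) on \(Y\). Sending \(y\) to the character \(g\mapsto\Pi(g)(y)\) maps \(S^k\) continuously into \(M(H^\infty(\Omega))\). Every character \(\xi\) satisfies \(|\sum\xi(F_i)^2-1|\le1/2\), so \(\Re\xi(F)\ne0\). The map \(\xi\mapsto\Re\xi(F)/|\Re\xi(F)|\) is a continuous left inverse.

(ii) Bass stable rank does not increase on passing to a quotient ring. So it suffices to show that the stable rank of \(H^\infty(\D^{2k})\) exceeds \(k\). The row
\[
\Bigl(y_1,\dots,y_k,\ 1-4\sum_{i\le k}y_iy_{k+i}\Bigr)
\]
is unimodular. A reduction of it, restricted to the points \((\zeta,\bar\zeta)\) with \(|\zeta|\le1/2\), would be a zero-free continuous map from a ball into \(\C^k\) that is the identity on the boundary. This contradicts Brouwer's theorem.

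A commutative unital Banach algebra is Hermite if and only if every stably trivial complex vector bundle on its maximal ideal space is trivial, and \(S^5\) carries a nontrivial stably trivial bundle; see \cite[\S2 and \S4]{BS}. By (i), this bundle pulls back to a nontrivial stably trivial bundle on \(M(H^\infty(\Omega))\).

(iii) Put \(X=H^\infty(\Omega)\) and \(Z=H^\infty(\D^2)\). By Theorem~\ref{te2}, each of these spaces is isomorphic to a complemented subspace of the other. P.~Beurling's interpolating functions \cite[Ch.~VII, Thm.~2.1]{Garnett}, applied in the third variable, show that \(\ell^\infty(Z)\) is complemented in \(H^\infty(\D^3)\), and hence in \(Z\). Pe\l czy\'nski's decomposition method gives first \(Z\cong\ell^\infty(Z)\), and then \(X\cong Z\).
\end{proof}

\end{document}
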